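\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\uf}{\mathfrak u}
\DeclareMathOperator{\Agr}{Agr}
\DeclareMathOperator{\cx}{cx}

\title{Oriented Ramsey numbers of bounded-degree digraphs\\ are polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $\Delta$ there is a constant $C$ such that every tournament on $n^C$ vertices contains every $n$-vertex acyclic digraph of maximum in-degree at most $\Delta$. This answers a question of Fox, He, and Wigderson.

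The main step is a proof of the Erd\H os--Hajnal conjecture for all poset tournaments. The same argument proves the conjecture for every permutation graph, and for every pair consisting of a comparability graph and its complement.
\end{abstract}

\section{Introduction}

\subsection{Background}
The \emph{oriented Ramsey number} $\vec r(D)$ of an acyclic digraph $D$ is the least $N$ for which $D$ appears in all tournaments on $N$ vertices. Undirected graphs of bounded degree have linear Ramsey numbers \cite{CRST}, and Buci\'c, Letzter, and Sudakov \cite{BLS} asked whether the same holds for acyclic digraphs. Fox, He, and Wigderson \cite{FHW} showed that it does not. They proved that for fixed $\Delta$ and large $n$, the largest value of $\vec r(D)$ over $n$-vertex acyclic digraphs of maximum degree $\Delta$ lies between
\[
n^{\Omega(\Delta^{2/3}/\log^{5/3}\Delta)}\qquad\text{and}\qquad n^{O_\Delta(\log n)},
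\]
and asked whether it is polynomial in $n$. Morawski and Wigderson \cite{MW} singled this out as a central problem of the area.

Good upper bounds are known under additional assumptions on $D$. For example, a bounded-degree acyclic digraph has linear oriented Ramsey number if it has bounded bandwidth \cite{Dra}, has bounded height \cite{FHW}, is graded \cite{MW}, or more generally has bounded graded bandwidth \cite{BMSW}. On the other hand, the growth can be super-polynomial if the edges of the tournament are $2$-colored \cite{FHW}, or if $D$ is only assumed to have bounded degeneracy \cite{BMSW2}.

We approach the question through the Erd\H os--Hajnal conjecture \cite{EH}. Call a vertex set \emph{homogeneous} if it is a clique or an independent set. A family $\mathcal H$ of graphs has the \emph{Erd\H os--Hajnal property} if, for some $\varepsilon>0$, every $N$-vertex graph with no induced copy of a member of $\mathcal H$ has a homogeneous set of size at least $N^\varepsilon$. The conjecture asserts that every single graph has this property. Alon, Pach, and Solymosi \cite{APS} proved it equivalent to the analogous statement for tournaments, in which one seeks a transitive subtournament of size $N^\varepsilon$. Among the known cases are the five-cycle \cite{CSSS}, classes of bounded VC-dimension and unions of two transitive tournaments \cite{NSS}, and, very recently, paths \cite{Ngu,HZZ}. The multicolor version was recently disproved by Hajebi \cite{Haj}.

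\subsection{Main results}
Our main result answers the question of Fox, He, and Wigderson. It only requires a bound on the in-degrees.

\begin{theorem}\label{thm:main}
For every $\Delta\ge1$ there exists $C$ such that every $n$-vertex acyclic digraph $D$ with maximum in-degree at most $\Delta$ satisfies $\vec r(D)\le n^C$.
\end{theorem}

By the lower bound above, $C$ must grow with $\Delta$. We deduce Theorem~\ref{thm:main} from a new case of the Erd\H os--Hajnal conjecture. By a \emph{poset on $[h]$} we mean a strict partial order $\prec$ on $[h]$ such that $i\prec j$ implies $i<j$. Its \emph{comparability graph} has the pairs $i\prec j$ as edges. Its \emph{poset tournament} is obtained by directing each pair $i<j$ from $j$ to $i$ if $i\prec j$, and from $i$ to $j$ otherwise. These tournaments were introduced by Chudnovsky, Kim, Liu, Seymour, and Thomass\'e \cite{CKLST}.

\begin{theorem}\label{thm:EH}
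Every poset tournament has the Erd\H os--Hajnal property. So does $\{H,\overline H\}$ for every comparability graph $H$.
\end{theorem}

The first statement extends the theorem of Nguyen, Scott, and Seymour \cite{NSS} on unions of two transitive tournaments. The second applies in particular to every bipartite $H$. If $H$ is a \emph{permutation graph}, meaning that $H$ and $\overline H$ are both comparability graphs, we may apply it to the disjoint union of $H$ and $\overline H$. This gives the following generalization of the result on paths in \cite{Ngu,HZZ}.

\begin{corollary}
Every permutation graph has the Erd\H os--Hajnal property.
\end{corollary}

Behind these results is a structure theorem for zero-one matrices.

\begin{definition}
Let $\chi:V\times V\to\{0,1\}$ be a finite matrix and let $P$ be a poset on $[h]$. A \emph{$P$-sequence} is a sequence $v_1,\dots,v_h\in V$ such that, for some $\sigma\in\{0,1\}$ and all $i<j$, we have $\chi(v_j,v_i)=\sigma$ if and only if $i\prec j$.

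We say that $\chi$ is \emph{$(k,C)$-tame} if there is $W\subseteq V$ with $|W|\ge k^{-C}|V|$ such that $\chi|_{W\times W}$ can be turned into a matrix with at most $k^C$ distinct rows by changing at most $|W|^2/k$ entries.
\end{definition}

\begin{theorem}\label{thm:tame}
For every poset $P$ there exists $C$ such that every matrix with no $P$-sequence is $(k,C)$-tame for all integers $k\ge C$.
\end{theorem}

For matrices of bounded VC-dimension, this conclusion holds with $W=V$ by Haussler's packing lemma \cite{Hau}. Matrices with no $P$-sequence can have unbounded VC-dimension, and Theorem~\ref{thm:tame} is the main new ingredient of the paper. To pass from it to Theorem~\ref{thm:EH} we use the iterative sparsification method of Nguyen, Scott, and Seymour, including their idea of studying a vertex with neighbors in many nearly pure blocks \cite{NSS}. Their induction is specific to bipartite patterns, and we replace it by one that handles arbitrary induced subgraphs.

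We prove Theorems~\ref{thm:tame}, \ref{thm:EH}, and~\ref{thm:main} in Sections~\ref{sec:tame}, \ref{sec:EH}, and~\ref{sec:main}, respectively. Each of these sections uses only the statement proved in the previous one. Section~\ref{sec:conc} contains some remarks.

\paragraph{Notation:} Logarithms are to base $2$. We write $|G|$ for the number of vertices of $G$. We identify a graph or a tournament with its adjacency matrix, which has zeros on the diagonal.

\section{Proof of Theorem \ref{thm:tame}}\label{sec:tame}

\subsection{Proof outline}
Fix a poset $P$ on $[h]$, and suppose that $\chi$ is not tame. We choose a typical vertex $w$, the \emph{root}. The \emph{sign} of a vertex $p$ is $\chi(w,p)$. We say that $q$ \emph{agrees at $p$} if $\chi(q,p)=\chi(w,p)$, and that $q$ \emph{disagrees at $p$} otherwise. We write $\Agr(X)$ for the set of vertices that agree at every element of $X$.

There are two ways to look for a $P$-sequence. In the first, we force agreement on the comparable pairs by choosing each vertex inside a set $\Agr(X)$. This works if we can keep finding distributions at whose samples the later vertices often disagree. Lemma~\ref{lem:light} describes what happens otherwise: given a distribution, there is always a large set of vertices that agree almost everywhere on it.

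In the second, we force disagreement on the comparable pairs. As $\chi$ is not tame, the row of $w$ cannot be predicted from a few other rows. Combined with Lemma~\ref{lem:light}, this gives large sets in which any few vertices disagree at a common vertex (Lemma~\ref{lem:disagree}). A second application of Lemma~\ref{lem:light}, together with a Nash equilibrium, ensures that independently chosen vertices agree. In both approaches, the remaining pairs are controlled by Ramsey theory.

\subsection{Two Ramsey lemmas}
We order finite sets of integers by putting $S<S'$ if the least element of $S\triangle S'$ lies in $S$. Thus every set precedes its proper subsets. Given a red/blue coloring of the pairs in a family of sets, a \emph{copy of $P$} is a sequence $S_1<\dots<S_h$ in which the pairs with $i\prec j$ have one color and all remaining pairs have the other.

We use the following case of the Graham--Rothschild theorem \cite{GR}. Given $a$ and $b$, if $m$ is large and the families of $b$ disjoint nonempty subsets of $[m]$ are $2$-colored, then there are disjoint nonempty $X_1,\dots,X_a\subseteq[m]$ such that all families consisting of unions of the $X_i$ have the same color. We always index the $X_i$ in the order of their least elements.

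\begin{lemma}\label{lem:lattice}
There exists $m$ such that every red/blue coloring of the pairs of nonempty subsets of $[m]$ has the following properties.
\begin{enumerate}
\item[(a)] There are $S_1<\dots<S_h$ such that $S_i\supsetneq S_j$ if and only if $i\prec j$, and all non-nested pairs among them have the same color.
\item[(b)] If all nested pairs are red and all disjoint pairs are blue, then there is a copy of $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a pair $S<S'$ \emph{crossing} if $S\setminus S'$, $S'\setminus S$, and $S\cap S'$ are nonempty and their least elements occur in this order. Crossing pairs correspond bijectively to families of three disjoint nonempty sets. Apply the Graham--Rothschild theorem with $b=3$ and $a=h^2+1$. The map $S\mapsto\bigcup_{i\in S}X_i$ preserves order, inclusion, disjointness, and crossing. We may therefore assume that all crossing pairs of subsets of $[a]$ have the same color.

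For (a), take $S_i=\{i,h+1\}\cup\{j:i\prec j\}$, and note that every non-nested pair is crossing. This also proves (b) if crossing pairs are blue. If they are red, label the comparable pairs of $P$ with distinct integers in $(h,a]$, and let $S_i$ consist of $i$ and the labels of the pairs containing $i$. Then $S_i,S_j$ cross if $i\prec j$, and are disjoint if $i,j$ are incomparable.
\end{proof}

Two cliques of a graph are \emph{far} if no clique meets both, that is, if they are disjoint and no edge joins them.

\begin{lemma}\label{lem:cliques}
There is a graph $\Gamma$ on a finite set of integers with the following property. If the pairs of nonempty cliques of $\Gamma$ are colored red and blue so that nested pairs are red and far pairs are blue, then there is a copy of $P$.
\end{lemma}
\begin{proof}
Take $m\ge h$ from Lemma~\ref{lem:lattice}, and take $m'$ from the Graham--Rothschild theorem with $a=m$ and $b=2$. Let $\Gamma_1$ be an ordered graph containing all ordered graphs on $m'$ vertices as induced subgraphs. By the Ne\v set\v ril--R\"odl theorem \cite{NR}, applied once for each clique size, there is an ordered graph $\Gamma$ such that every coloring of its cliques with $2^{2^{m'}}$ colors admits an induced ordered copy of $\Gamma_1$ in which cliques of equal size have equal colors.

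Color each clique of size at most $m'$ by recording the colors of all its partitions into two nonempty sets. In the resulting copy of $\Gamma_1$, the color of a disjoint pair whose union is such a clique depends only on how the two sets interleave. This defines a coloring of the disjoint pairs of subsets of $[m']$. Choose $X_1,\dots,X_m\subseteq[m']$ so that all disjoint pairs of unions have the same color.

If this color is blue, apply Lemma~\ref{lem:lattice}(b) to the unions of the $X_i$ inside a clique of size $m'$. If it is red, find a copy of a graph on $[m']$ in which $X_1,\dots,X_h$ are cliques, with all edges between $X_i$ and $X_j$ when $i\prec j$, and none when $i,j$ are incomparable. These cliques form a copy of $P$.
\end{proof}

\subsection{Choosing the root}
Suppose from now on that Theorem~\ref{thm:tame} fails for $P$. Then for every large $n$ there are $k\ge n$ and a matrix $\chi$ on a set $V$ which has no $P$-sequence and is not $(k,n)$-tame. Put
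\[
\theta=\lceil\sqrt n\log k\rceil\qquad\text{and}\qquad q_l=k^{(l!)^2},
\]
and let $s$ be maximal with $q_s\le2^\theta$. Note that $s\to\infty$ with $n$. Sample $q_s$ vertices uniformly and independently, let $Q_l$ be the set of the first $q_l$ of them, and let $Q=Q_s$.

A \emph{class of level $l$} is a set of all vertices whose rows have prescribed entries in at most $l$ given columns from $Q_l$. Call $(u,u')\in V^2$ \emph{misleading} if, for some $1\le l<s$ and some class $B$ of level $l$, the rows of $u$ and $u'$ coincide on $B\cap Q_{l+1}$ but differ at more than $q_{l+1}^{-1/2}|V|$ elements of $B$. A given pair is misleading with probability at most
\[
\sum_{l\ge1}(3q_l)^l\exp\bigl(-\tfrac12\sqrt{q_{l+1}}\bigr)\le k^{-3n},
\]
as $\sqrt{q_2}=k^2$ and $k\ge n$. Fix a sample with at most $k^{-3n}|V|^2$ misleading pairs.

To keep track of union bounds, we use Kolmogorov complexity \cite{LV}. Let $\cx(x)$ be the length of the shortest binary program that outputs the finite object $x$ when given $\chi,k,n$, and the sample. At most $2^j$ objects have complexity $j$, so we may choose the root $w$ such that
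\begin{equation}\label{eq:typical}
|Z|\ge4^{-\cx(Z)-1}|V|\qquad\text{whenever }w\in Z\subseteq V.
\end{equation}

\begin{lemma}\label{lem:root}
There is an absolute constant $l_0$ such that if $l_0\le l<s$ and $X\subseteq Q_l$ has size at most $l$, then fewer than $k^{-n}|V|$ vertices of $\Agr(X)$ agree at all elements of $\Agr(X)\cap Q_{l+1}$.
\end{lemma}
\begin{proof}
Suppose otherwise, and let $B=\Agr(X)$. Partition $B$ according to the restrictions of the rows to $B\cap Q_{l+1}$, and let $W$ be the union of the parts of size at least $k^{-n}|V|$. Then $w\in W$, and $\cx(W)=O(l\log q_l)$ since $W$ is determined by $l$, $X$, and the signs on $X$. By \eqref{eq:typical}, for large $l$ we have
\[
|W|\ge q_l^{-O(l)}|V|\ge2k\,q_{l+1}^{-1/2}|V|.
\]
Each of the at most $k^n$ parts $Z$ of $W$ has a vertex that forms a misleading pair with at most $k^{-2n}|V|\le k^{-n}|Z|$ others. Replace all rows in $Z$ by the row of this vertex. In $W\times W$, this changes at most $k^{-n}|W|^2+q_{l+1}^{-1/2}|V||W|\le|W|^2/k$ entries. So $\chi$ is $(k,n)$-tame, a contradiction.
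\end{proof}

We now take an ultraproduct of all these objects along a nonprincipal ultrafilter on the values of $n$, and keep their names. An object is \emph{internal} if it is the ultraproduct of a sequence of objects. We use three standard facts, for which see \cite{Gol}. First-order statements about finite objects transfer to internal ones; in particular, there is still no $P$-sequence. Countably many internal sets with the finite intersection property have a common element (\emph{saturation}). An internal probability measure induces a countably additive measure, its \emph{Loeb measure}, on the $\sigma$-algebra generated by the internal sets.

From now on $\N$ denotes the ordinary positive integers, ``finite'' has its ordinary meaning, and $\eta,\varepsilon$ are ordinary positive rationals. Let $Q_\infty=\bigcup_{l\in\N}Q_l$. An internal object is \emph{simple} if its complexity is at most $c\theta$ for some $c\in\N$. Every element of $Q$ is simple, and so is anything computed by a fixed algorithm from finitely many simple objects.

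\subsection{Finding vertices that agree}
We will apply the next lemma twice, so we state it in some generality. Let $\Omega$ be an ultraproduct of finite sets, with an internal map to $Q$. Signs and agreement for elements of $\Omega$ refer to their images. Let $\Omega_1\subseteq\Omega_2\subseteq\cdots$ be internal subsets of $\Omega$, and let $\Omega_\infty=\bigcup_{l\in\N}\Omega_l$. In the first application $\Omega=Q$ and \emph{admissible} means simple; in the second, it means internal.

A \emph{base} is a family $\cF$ of admissible subsets of $\Omega$ such that
\begin{itemize}
\item $\cF$ is closed under finite intersections, and is the union of internal families $\cF_1\subseteq\cF_2\subseteq\cdots$,
\item every member of $\cF$ meets $\Omega_\infty$, and
\item for every $p\in\Omega_\infty$, the set of elements that agree at $p$ belongs to $\cF$.
\end{itemize}
An admissible set is \emph{large} if it meets $F\cap\Omega_\infty$ for every $F\in\cF$. The sets that are not large form a proper ideal in the Boolean algebra of admissible sets. By an \emph{ultrafilter} we now mean an ultrafilter of this algebra that consists of large sets. Every such ultrafilter contains $\cF$.

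A \emph{law on $A$} is an admissible probability measure $\mu$, supported on $A\cap\Omega_l$ for some $l\in\N$, whose support has constant sign. The laws form a union of internal families $\mathcal M_1\subseteq\mathcal M_2\subseteq\cdots$. We write
\[
d_\mu(q)=\mu\{p:q\text{ disagrees at }p\}\qquad\text{and}\qquad L_\eta(\mu)=\{q\in\Omega:d_\mu(q)\le\eta\}.
\]
The set $L_\eta(\mu)$ is admissible, as it depends on $w$ only through one sign.

\begin{lemma}\label{lem:light}
For every base there is an ultrafilter $\uf$ with the following property. For every $\eta$ there is $A\in\uf$ such that $L_\eta(\mu)\in\uf$ for all laws $\mu$ on $A$.
\end{lemma}
\begin{proof}
For an ultrafilter $\uf$, let $\beta(\uf)\in[0,1]$ be the infimum of those $\eta$ for which such an $A$ exists. Suppose that $\beta(\uf)>0$ for all $\uf$. In each of two cases we find a $P$-sequence.

\medskip\noindent\emph{Case 1: some $\uf$ has $0<\beta=\beta(\uf)<1$.}
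Fix a small $\varepsilon$. There is $A_0\in\uf$ such that, for every law $\nu$ on $A_0$, we have $d_\nu\le\beta+\varepsilon$ on a member of $\uf$. On the other hand, every $A\in\uf$ with $A\subseteq A_0$ carries a law $\mu$ such that $d_\mu\ge\beta-\varepsilon$ on a member of $\uf$. Given a partition of the support of such a $\mu$ into finitely many admissible parts $S$, apply the upper bound to the conditional laws $\mu|S$. We find that
\begin{equation}\label{eq:even}
\sum_S\mu(S)\,\bigl|d_{\mu|S}(q)-\beta\bigr|\le3\varepsilon
\end{equation}
for all $q$ in some member of $\uf$.

Choose such laws $\mu_1,\dots,\mu_h$ in turn, as follows. Given $\mu_1,\dots,\mu_{j-1}$, the weak regularity lemma \cite{FK} partitions their supports into finitely many parts so that the disagreement matrix between any two of them is within $\varepsilon$, in the weighted cut norm, of a $[0,1]$-valued matrix that is constant on products of parts. These partitions can be found by search, so we may take them to be admissible. Choose $\mu_j$ so that every $q$ in its support satisfies \eqref{eq:even} for each of these $j-1$ partitions.

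Sample $p_i\sim\mu_i$ independently. Fix a pattern of agreements and disagreements among $p_1,\dots,p_{j-1}$, and let $\pi$ be its probability. Fix also $p_j$, and let $X_i$ be either the set where $p_j$ disagrees or the set where it agrees. Put $\beta_i=\beta$ or $\beta_i=1-\beta$, respectively. The probability that the pattern holds and $p_i\in X_i$ for all $i<j$ is $\pi\prod_i\beta_i+O_h(\varepsilon)$. Indeed, we may replace the matrices one at a time by their approximations, replace the indicator of each $X_i$ by $\beta_i$ using \eqref{eq:even}, and then restore the matrices. By induction, every pattern on $p_1,\dots,p_h$ has probability at least $\min(\beta,1-\beta)^{h^2}-O_h(\varepsilon)>0$. As the sign of each $p_i$ is fixed, one of these patterns gives a $P$-sequence.

\medskip\noindent\emph{Case 2: $\beta(\uf)=1$ for all $\uf$.}
Let $I$ be the family of nonempty subsets of $[m]$, with $m$ as in Lemma~\ref{lem:lattice}. Put $\rho=2^{-|I|^2}$, fix $\eta$ with $4\eta|I|^2<\rho^{2^{|I|}}$, and let $H(\mu)=\Omega\setminus L_{1-\eta}(\mu)$. A \emph{cover} of an admissible set $A$ is a finite, possibly empty, list of laws $\mu$ on $A$ such that $A\setminus\bigcup_\mu H(\mu)$ is not large. Every $A$ has a cover. Otherwise some ultrafilter would contain $A$ and $L_{1-\eta}(\mu)$ for all laws $\mu$ on $A$, and would have $\beta\le1-\eta$.

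We need an internal way to choose covers. By saturation, there is an internal function $\lambda$ on $\Omega$ with $\Omega_l=\{\lambda\le l\}$ for all $l\in\N$. Given $A$, \emph{rule $r$} chooses a set $F\in\cF_r$ and a list of at most $r$ laws on $A$ from $\mathcal M_r$ so as to maximize the minimum of $\lambda$ on $(F\cap A)\setminus\bigcup_\mu H(\mu)$. Here $\min\varnothing=\infty$, and ties are broken internally. The rule \emph{succeeds} if this minimum is not finite, in which case the list is a cover. Success is a countable intersection of internal conditions, and for each admissible $A$, rule $r$ succeeds for all large $r\in\N$.

Given $M\in\N$ and $r_S\in\N$ for $S\in I$, we define a random array. An \emph{address} $a$ for $S\in I$ assigns a pair $(c_R,g_R)\in[r_R]\times[M]$ to every $R\supsetneq S$ in $I$. It restricts to an address for each such $R$, which we also denote by $a$. Going through $I$ in increasing order, for each address $a$ for $S$ let
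\[
A_S(a)=\bigl\{q\in\Omega:\ q\in H(\mu_R(a,c_R))\text{ and $q$ agrees at }p_R(a,c_R,g_R)\text{ for all }R\supsetneq S\bigr\}.
\]
Let $\mu_S(a,1),\mu_S(a,2),\dots$ be the list that rule $r_S$ chooses for $A_S(a)$, and let $p_S(a,c,1),\dots,p_S(a,c,M)$ be fresh independent samples from $\mu_S(a,c)$. Addresses that refer to a missing entry of a list are discarded.

Call $g\in[M]^I$ \emph{good} if the rule succeeds for every $S$ at every address whose second coordinates are given by $g$. The joint distribution of the finitely many sets $A_S(a)$ involved here depends on neither $g$ nor $M$. By countable additivity, we can therefore choose the $r_S$ in turn, independently of $M$, so that each $g$ is good with Loeb probability at least $7/8$.

For $R\supsetneq S$, the element $p_S(a,c,t)$ lies in $H(\mu_R(a,c_R))$. Given this law, it is independent of the samples $p_R(a,c_R,t')$ with $t'\ne g_R$. The array has polynomial size in $M$. So for large $M$, the inequalities of Markov and Chernoff give an outcome in which at least half of all $g$ are good, and
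\begin{equation}\label{eq:siblings}
\text{each }p_S(a,c,t)\text{ agrees at }p_R(a,c_R,t')\text{ for at most }2\eta M\text{ values of }t'.
\end{equation}

Fix this outcome and any ultrafilter $\uf$. For good $g$, define $c_S$ in increasing order of $S$ as the least $c$ with $H(\mu_S(a,c))\in\uf$, where $a=(c_R,g_R)_{R\supsetneq S}$. Such a $c$ exists because $A_S(a)\in\uf$ by induction, and its list is a cover. Put $p_S(g)=p_S(a,c_S,g_S)$. This element depends only on the coordinates $g_R$ with $R\supseteq S$, and its sign does not depend on $g_S$.

Color each good $g$ by the values $\chi(p_S(g),p_R(g))$ on all non-nested pairs $R<S$. Some color class has density at least $\rho$. Choose $g,g'\in[M]^I$ uniformly and independently. By $|I|$ applications of the Cauchy--Schwarz inequality, the whole box $\prod_S\{g_S,g'_S\}$ lies in this class with probability at least $\rho^{2^{|I|}}$. For good $g$, put $p_S=p_S(g)$ and $p'_S=p_S(a,c_S,g'_S)$. By \eqref{eq:siblings} and the choice of $\eta$, we may fix $g,g'$ so that the box lies in the class and, for all $R\supsetneq S$, both $p_S$ and $p'_S$ disagree at $p'_R$. By construction, both agree at $p_R$. For non-nested $R<S$, the value $\chi(p_S,p_R)$ does not change if we add a prime to either or both elements, as each of the four pairs comes from a vertex of the box.

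By Lemma~\ref{lem:lattice}(a), there are $S_1<\dots<S_h$, nested according to $P$, such that this value is a constant $1-\sigma$ on the non-nested pairs. Let $v_i=p_{S_i}$ if its sign is $\sigma$, and $v_i=p'_{S_i}$ otherwise. Then $\chi(v_j,v_i)=\sigma$ whenever $i\prec j$, so we have a $P$-sequence.
\end{proof}

\subsection{Finding common disagreements}
\begin{lemma}\label{lem:disagree}
For $\Omega=Q$ and $\Omega_l=Q_l$, there is a base $\cG$ with the following property. For all $A\in\cG$ and $d\in\N$, there is $Z\in\cG$ such that any $d$ or fewer elements of $Z$ disagree at a common element of $A\cap Q_\infty$.
\end{lemma}
\begin{proof}
Here admissible means simple. Call $E\subseteq Q$ \emph{known} if $E$, together with the signs of its elements, is simple. Let $\cF$ consist of the sets $(Q\cap\Agr(X))\setminus E$ with $X\subseteq Q_\infty$ finite and $E$ known. The set $\Agr(X\cup E)$ is simple and contains $w$, so by \eqref{eq:typical} it has at least $2^{-O(\theta)}|V|>k^{-n}|V|$ elements. By Lemma~\ref{lem:root}, $E$ does not contain $\Agr(X)\cap Q_\infty$. It follows that $\cF$ is a base.

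Let $\uf$ be given by Lemma~\ref{lem:light}, and let $A_j\in\uf$ correspond to $\eta=1/j$. Let $\cG$ consist of the finite intersections of members of $\cF$, sets $A_j$, and sets $L_{1/j}(\mu)$ with $\mu$ a law on $A_j$. Then $\cF\subseteq\cG\subseteq\uf$, and $\cG$ is a base.

Fix $A$ and $d$; we may assume that $A\subseteq A_{2d}$. Order $A$ by first appearance in the sample, and let $c\in\N$ be large. For $v\in V$, let $J(v)$ be the shortest initial segment of $A$ on which at most $2^{-c\theta}|V|$ rows coincide with the row of $v$, or all of $A$ if there is no such segment. The set $J(w)$ is known. Indeed, given $A$ and $c$, it suffices to specify its length, its last sign, and one of at most $2^{c\theta}$ possibilities for the other signs. As $A$ is large, $J(w)$ misses an element of $A\cap Q_\infty$. Hence $J(w)\ne A$, and $J(w)\subseteq Q_l$ for some $l\in\N$.

For $Y=(y_1,\dots,y_d)\in Q^d$, let $D_Y$ be the set of columns in which the rows $y_1,\dots,y_d$ all coincide. Say that $Y$ \emph{fits} $v$ if the rows of $v$ and $y_1$ coincide on $D_Y\cap J(v)$. Call $v$ \emph{exposed} if $J(v)\ne A$ and, for every internal probability measure $\mu$ on $J(v)$, some $Y$ that fits $v$ has $\mu(D_Y)\ge1/2$.

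We claim that at most $2^{d\theta-c\theta/2}|V|$ vertices are exposed. Choose $v$ uniformly and reveal its row on $A$ in order. Let $\pi_p(v)$ be the conditional probability of the entry $\chi(v,p)$ given the earlier entries. For fixed $Y$, put
\[
\xi_Y(v)=\prod_{p\in D_Y\cap J(v)}\frac{\mathbf 1[\chi(v,p)=\chi(y_1,p)]}{\pi_p(v)}.
\]
The earlier entries determine whether $p\in J(v)$, and each factor has conditional expectation at most $1$. Thus $\mathbb E\,\xi_Y\le1$. If $v$ is exposed, then $\sum_{p\in J(v)}\log(1/\pi_p(v))\ge c\theta$. Taking $\mu(p)$ proportional to $\log(1/\pi_p(v))$, we obtain a $Y$ with $\xi_Y(v)\ge2^{c\theta/2}$. The claim follows from Markov's inequality and a union bound over $Y$.

The set of exposed vertices can be computed by linear programming, so its complexity is $O(\cx(A)+\log(cd))$. For large $c$, \eqref{eq:typical} therefore shows that $w$ is not exposed. So there is a probability measure $\mu$ on $J(w)$ with $\mu(D_Y)<1/2$ for every $Y$ that fits $w$. We may take $\mu$ rational, and the first such $\mu$ is simple because $J(w)$ is known.

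Conditioning on the sign splits $\mu$ into at most two laws $\nu$ on $A_{2d}$. Let $Z\in\cG$ be the intersection of the corresponding sets $L_{1/(2d)}(\nu)$. If $Y\in Z^d$, then all its entries agree on a set of $\mu$-measure at least $1/2$, so $\mu(D_Y)\ge1/2$. Hence $Y$ does not fit $w$, which means that all its entries disagree at some element of $J(w)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tame}}
\begin{proof}[Proof of Theorem \ref{thm:tame}]
Let $\cG=\bigcup_l\cG_l$ be given by Lemma~\ref{lem:disagree}. From now on, admissible means internal. Let $\Omega$ be the set of pairs $(p,Z)$ with $p\in Q$ and $Z\subseteq Q$ internal, mapped to $Q$ by the first coordinate, and let $\Omega_l=Q_l\times\cG_l$. A \emph{$d$-selector} is an internal map $\phi$ assigning to each $Z$ a subset of $Z$ of size at most $d$. By Lemma~\ref{lem:disagree}, the sets
\[
F(A,\phi)=\{(p,Z):p\in A\text{ and all elements of }\phi(Z)\text{ disagree at }p\},
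\]
where $A\in\cG$ and $\phi$ is a $d$-selector for some $d\in\N$, form a base.

Let $\Gamma$ be given by Lemma~\ref{lem:cliques}, let $S_1<\dots<S_d$ be its nonempty cliques, and let $\eta=1/(2d^2)$. Apply Lemma~\ref{lem:light} to obtain $\uf$ and a set $A^*\in\uf$ corresponding to $\eta$. We may assume that $A^*$ has constant sign. A \emph{move of level $l$} is a pair $(Z,\psi)$, where $Z\in\cG_l$ and $\psi$ is an internal map that sends each $Y\subseteq Z$ of size at most $d$ to a vertex $p\in Q_l$ such that $(p,Z)\in A^*$ and all elements of $Y$ disagree at $p$.

We claim that for every $A\in\cG$ and every law $\mu$ on $A^*$, there is a move of finite level all of whose values $p$ satisfy $p\in A$ and $d_\mu(p)\le\eta$. Otherwise, for each $l\in\N$ there is a $d$-selector $\phi$ such that $F(A,\phi)\cap\Omega_l$ misses $A^*\cap L_\eta(\mu)$. By saturation, one $\phi$ works for all $l\in\N$. This is impossible, as $A^*\cap L_\eta(\mu)\in\uf$ is large.

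By saturation again, the level can be bounded uniformly when $(A,\mu)$ ranges over an internal set. We can therefore choose $l_0\le l_1\le\dots\le l_d$ in $\N$, with $A^*\cap\Omega_{l_0}\neq\varnothing$, such that level $l_j$ suffices whenever $A$ is an intersection of at most $d$ members of $\cG_{l_{j-1}}$ and $\mu$ is supported on $A^*\cap\Omega_{l_{j-1}}$.

Consider the following game, whose players are the cliques. Player $S=S_j$ sees only the sets $Z_R$ chosen by the cliques $R\supsetneq S$, and must choose a move $(Z_S,\psi_S)$ of level $l_j$ whose values lie in all these sets. A pure strategy specifies such a move for every possible observation. Once all moves have been chosen, define
\[
p_S=\psi_S\bigl(\{p_{S'}:\varnothing\ne S'\subsetneq S\}\bigr),
\]
starting from the smallest cliques. This is well defined since $p_{S'}\in Z_S$, and it guarantees that $p_{S'}$ disagrees at $p_S$ whenever $S'\subsetneq S$. The \emph{cost} to $S$ is the number of cliques $R<S$ far from $S$ such that $p_S$ disagrees at $p_R$.

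This is an ultraproduct of finite games, so it has an internal Nash equilibrium in independent mixed strategies \cite{Nash}. We claim that each player $S$ has expected cost at most $\eta d$. We may assume that some $R<S$ is far from $S$. Let $\mu$ be the average of the distributions of $(p_R,Z_R)$ over all such $R$. Player $S$ could switch to a pure strategy in which all values $p$ of all moves satisfy $d_\mu(p)\le\eta$. Now $(p_R,Z_R)$ depends only on the strategies of the cliques meeting $R$, and $p_S$ only on those of the cliques meeting $S$. As $R$ and $S$ are far, the switch does not affect $p_R$, and $p_R$ is independent of $p_S$. The expected cost after the switch is thus at most $\eta d$, which proves the claim.

The total expected cost is at most $\eta d^2<1$, so in some outcome all costs are zero. For $R<S$, color the pair red if $p_S$ disagrees at $p_R$, and blue otherwise. Nested pairs are red and far pairs are blue, so Lemma~\ref{lem:cliques} gives a copy of $P$. All the $p_S$ have the same sign, so the corresponding vertices form a $P$-sequence. This contradiction completes the proof.
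\end{proof}

\section{Proof of Theorem \ref{thm:EH}}\label{sec:EH}

\subsection{Proof outline}
All objects are now finite. Fix $C\ge2$ and a class $\cC$ of graphs, closed under induced subgraphs, whose members are $(k,C)$-tame for all $k\ge C$. Call a finite family $\mathcal H$ of graphs \emph{forced} if, for some $\varepsilon>0$, every $G\in\cC$ with no induced member of $\mathcal H$ has a homogeneous set of size at least $|G|^\varepsilon$. We show by induction that every single graph is forced.

Tameness lets us find a near blow-up of a forced graph, together with vertices that have neighbors in all its blocks. The difficulty is that we do not control the edges between neighbors of the same vertex. We therefore iterate this step many times. Either the uncontrolled edges from one iteration behave as expected, and we can add a vertex, or so many behave unexpectedly that we can use them to build any graph.

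\subsection{Extending a forced family}
A \emph{$t$-extension} of a graph $F$ is a graph on $(V(F)\times[t])\cup[t]$ such that
\begin{itemize}
\item for $u\ne v$ and $a\ne b$, the vertices $(u,a)$ and $(v,b)$ are adjacent if and only if $uv\in E(F)$, and
\item for some $\sigma\in\{0,1\}$, the adjacency between $a\in[t]$ and $(u,b)$ equals $\sigma$ if and only if $a=b$.
\end{itemize}

\begin{lemma}\label{lem:extension}
If $\mathcal H$ is forced and $t\ge1$, then the family of $t$-extensions of members of $\mathcal H$ is forced.
\end{lemma}
\begin{proof}
Let $\varepsilon$ be the exponent for $\mathcal H$, and put $c=1/(2t)$ and $M=1+\lceil3/\varepsilon\rceil$. Choose $y_0$ small with $1/y_0$ an integer, then $K\ge6M(2C+2)$ large, and then $\tau$ small. We show that every $G\in\cC$ with no induced $t$-extension has $\alpha(G)\omega(G)\ge|G|^\tau$. Let $G$ be a smallest counterexample and $N=|G|$, so that $N^\tau>2$.

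Call $X$ \emph{$y$-restricted} if $G[X]$ or its complement has maximum degree at most $y|X|$, and call $y$ \emph{feasible} if there is such a set of size at least $y^KN$. By R\"odl's theorem \cite{Rod}, a graph omitting a fixed induced subgraph has a $y_0$-restricted set of linear size, so $y_0$ is feasible for large $K$. The first term of $y_0,y_0^2,y_0^4,\dots$ that is at most $N^{-2\tau}$ is not feasible, since the corresponding set would have at least $\sqrt N$ vertices and a homogeneous subset of size at least $N^{2\tau}/2\ge N^\tau$. So there is a term $y\ge N^{-2\tau}$ such that $y$ is feasible and $y^2$ is not. Note that $y^{2K}N\ge\sqrt N$.

Let $X$ witness that $y$ is feasible. We assume that $G[X]$ has small maximum degree. The other case is identical, with edges and non-edges exchanged and $\sigma=0$.

There is $X'\subseteq X$ with $|X'|\ge|X|/2$ such that
\begin{equation}\label{eq:expand}
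\text{if $A\subseteq X'$ and $|A|\ge y^{2K}N$, then at least $y^c|X'|$ vertices of $X'$ have a neighbor in $A$.}
\end{equation}
Otherwise, we could repeatedly remove a violating set of size $\lceil y^{2K}N\rceil$ together with its neighbors. This would give at least $y^{-c}/4$ such sets with no edges between them. By minimality of $G$, we would have $\alpha(G)\omega(G)\ge\frac14y^{-c}(y^{2K}N)^\tau\ge N^\tau$.

Put $R=y^{-M}$ and $k=R^6$. Apply tameness to $G[X']$, and partition the resulting set $W$ according to the rows of the modified matrix. Choose $v_1,\dots,v_R\in W$ uniformly and independently, and let $W_i$ be the part containing $v_i$. For $i\ne j$, call a pair in $W_i\times W_j$ \emph{wrong} if its adjacency differs from that of $v_iv_j$. Changing one endpoint at a time and using symmetry, we see that the expected proportion of wrong pairs is at most $4/k$. We may thus assume that these proportions sum to at most $8R^2/k$, that the $v_i$ are distinct, and that
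\[
|W_i|\ge k^{-C-1}|W|\ge\tfrac12k\,y^{2K}N\qquad\text{for all }i.
\]
Let $m=\lceil2y^{2K}N\rceil$. Choose disjoint sets $B_i\subseteq W_i$ of size $m$ in turn, each uniformly among the unused vertices. At least half of $W_i$ is always unused, so the expected proportions of wrong pairs grow by a factor of at most $4$. Hence we may assume that each $B_i\times B_j$ has at most $R^{-3}m^2$ wrong pairs.

If $y^{-3}$ of the $v_i$ were homogeneous, then the union of their blocks would have density at most $y^3+R^{-3}\le y^2/4$ in $G$ or in its complement. Deleting at most half of its vertices would leave a $y^2$-restricted set, making $y^2$ feasible. As $(yR)^\varepsilon\ge y^{-3}$, it follows that any $yR$ of the $v_i$ contain an induced member of $\mathcal H$.

For each $i$, take a maximal partial map $x_i:X'\to B_i$ that sends vertices to neighbors and uses each value at most $\lceil2|X'|/m\rceil$ times. At most half of $B_i$ reaches this limit, and every vertex with a neighbor among the rest lies in the domain. By \eqref{eq:expand}, the domain has size at least $y^c|X'|$. For uniform $b\in X'$, the vertex $x_i(b)$ takes each value with probability at most $3/m$.

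Choose $b_1,\dots,b_t\in X'$ uniformly and independently. For each $i$, they all lie in the domain of $x_i$ with probability at least $y^{1/2}$. Discard such an $i$ if, for some $a\ne a'$, the vertex $x_i(b_a)$ is equal or adjacent to $b_{a'}$, or forms a wrong pair with some $x_j(b_{a'})$, $j\ne i$. The expected number of remaining indices is at least
\[
R\,(y^{1/2}-3t^2y-9t^2R^{-2})\ge yR.
\]
Fix an outcome with at least this many. Some set $J$ of remaining indices has $G[\{v_i:i\in J\}]$ isomorphic to a member of $\mathcal H$. The vertices $x_i(b_a)$ and $b_a$, for $i\in J$ and $a\in[t]$, are distinct and induce a $t$-extension of it, a contradiction.
\end{proof}

\subsection{Adding a vertex}
The \emph{lexicographic power} $J^r$ of a graph $J$ has vertex set $V(J)^r$, and two sequences are adjacent if their first differing entries are adjacent in $J$.

\begin{lemma}\label{lem:power}
Let $J$ be a graph on $h\ge2$ vertices, let $q\ge1$ and $\delta>0$, and let $r$ be sufficiently large. Suppose that a graph $Z$ on $V(J^r)$ has an edge inside every induced copy of $J$ in $J^r$. Then every set $X\subseteq V(J^r)$ of density at least $\delta$ contains a $q$-clique of $Z$.
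\end{lemma}
\begin{proof}
We use induction on $q$, the case $q=1$ being trivial. Suppose that $X$ has density $\delta'\ge\delta$ among the sequences with a given prefix. If it has density less than $\delta/2$ under one of the $h$ extensions of this prefix, then it has density at least $\delta'+\delta/(2h)$ under another. So there is a prefix of length at most $2h/\delta$ whose extensions define subsets $X_1,\dots,X_h$ of $X$, each of relative density at least $\delta/2$. Every transversal of these sets induces $J$, so $Z$ has density at least $h^{-2}$ between two of them. Some vertex of $X$ therefore has a set of $Z$-neighbors in $X$ of density at least $\delta/(2h^2)$ in a slightly smaller power of $J$. Apply the induction hypothesis to this set.
\end{proof}

\begin{lemma}\label{lem:forced}
For every graph $H$, the family $\{H\}$ is forced.
\end{lemma}
\begin{proof}
This is trivial for $|H|\le2$. Let $J=H-v$ have $h\ge2$ vertices, and suppose that it is forced.

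We first recall the substitution argument of \cite{APS}. If $J_1$ and $J_2$ are forced and $G\in\cC$ has no homogeneous set of size $|G|^\delta$, then every set of $m=|G|^{O(\delta)}$ vertices contains both of them. So $G$ has at least $(|G|/m)^{|J_1|}$ copies of $J_1$. For any $u\in V(J_1)$ and small $\delta$, some copy of $J_1-u$ then has at least $m$ extensions, and these contain $J_2$. Hence the graph obtained by substituting $J_2$ for $u$ is forced. In particular, $F=J^r$ is forced, where we take $r$ large in terms of $h$.

Let $\ell$ be the number of induced copies of $J$ in $F$, and index them by $e\in[\ell]$. Apply Lemma~\ref{lem:extension} $\ell$ times, with $t$ large. It suffices to find $H$ in every graph obtained from $F$ by $\ell$ successive $t$-extensions. Such a graph has vertices $(u,g)$, for $u\in V(F)$ and $g\in[t]^\ell$, with the following properties.
\begin{enumerate}
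\item[(i)] If $u\ne u'$ and $g,g'$ differ in every coordinate, then $(u,g)$ and $(u',g')$ have the same adjacency as $u$ and $u'$.
\item[(ii)] For each $e$ there is $\sigma_e\in\{0,1\}$, and for each $(a_e,\dots,a_\ell)$ there is a further vertex, such that the following holds whenever $g_f\ne a_f$ for all $f>e$: the adjacency of this vertex to $(u,g)$ equals $\sigma_e$ if and only if $g_e=a_e$.
\end{enumerate}
By the product Ramsey theorem \cite{GRS}, we may restrict each coordinate to $|F|+1$ values, renamed $0,\dots,|F|$, so that the adjacency of $(u,g)$ and $(u',g')$ depends only on $u,u'$ and on which of $<,=,>$ holds in each coordinate.

Choose vectors $g(u)$ so that, for each $e$, the map $u\mapsto g_e(u)$ is a bijection from $V(F)$ to $\{1,\dots,|F|\}$ sending the $e$th copy of $J$ to an interval. Call a pair $uu'$ in this copy \emph{$e$-sensitive} if making their $e$th coordinates equal changes the adjacency of $(u,g(u))$ and $(u',g(u'))$.

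Suppose that for some $e$ no pair is $e$-sensitive. Take the vertices $(u,g(u))$ with $u$ in the $e$th copy, and reset the $e$th coordinate to $0$ for those whose adjacency to $v$ in $H$ is $\sigma_e$. They still induce $J$. Together with the vertex given by (ii) for $(0,\dots,0)$, they induce $H$.

Otherwise, select one $e$-sensitive pair for each $e$, and let $Z$ be the graph of selected pairs. Assign to each edge of $Z$ an index $e$ that selected it, so that distinct edges have distinct indices. By Lemma~\ref{lem:power}, $Z$ has a clique of size $(h+1)^5$. A random $(h+1)$-subset $Y$ of this clique has, with positive probability, the property that the copy of $J$ assigned to each of its pairs contains no third vertex of $Y$. Fix such a $Y$, and consider the vertices $(u,g(u))$ with $u\in Y$. For any pair in $Y$, making the assigned coordinate equal changes the adjacency of this pair, and changes no order relation for any other pair. We can thus set all adjacencies independently, and in particular obtain $H$.
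\end{proof}

\subsection{Proof of Theorem \ref{thm:EH}}
\begin{proof}[Proof of Theorem \ref{thm:EH}]
Given a poset $P_0$ on $[h]$, extend it to a poset $P$ on $[2h]$ by putting $i\prec h+j$ whenever $i\preceq j$ in $P_0$. In any $P$-sequence the vertices $v_1,\dots,v_h$ are distinct, because $\chi(v_{h+i},v_i)\ne\chi(v_{h+i},v_j)$ for $i<j\le h$.

If $H$ is the comparability graph of $P_0$, then graphs with no induced $H$ or $\overline H$ have no $P$-sequence. By Theorem~\ref{thm:tame}, we may take $\cC$ to be this class. Lemma~\ref{lem:forced} now gives the second statement.

Next let $U$ be the poset tournament of a poset $P_1$. Let $P_0$ be the disjoint union of $P_1$ and its dual, with the elements of the dual listed in reverse order. A $P$-sequence in a tournament contains $U$: on the copy of $P_1$ if $\sigma=1$, and on the dual if $\sigma=0$. So $U$-free tournaments are $(k,C)$-tame for some $C\ge2$ and all $k\ge C$.

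Let $\cC$ consist of the graphs formed by the backward edges in orderings of $U$-free tournaments. The matrix of such a graph is the sum, modulo $2$, of the matrices of the tournament and of the order. On any set $W$, the latter is within $|W|^2/k^2$ entries of a matrix with at most $k^2$ distinct rows. Applying tameness with $k^2$, we see that the members of $\cC$ are $(k,2C+2)$-tame. By a theorem of R\"odl and Winkler \cite{RW}, there is a graph $H$ all of whose orderings contain a given ordered graph as an induced subgraph. Taking the backward edges of an ordering of $U$, we obtain $H\notin\cC$. By Lemma~\ref{lem:forced}, all graphs in $\cC$ have homogeneous sets of polynomial size, and these sets induce transitive subtournaments.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
We first map $D$ homomorphically to a fixed poset tournament, and then make the map injective by dependent random choice \cite{FS}. The next lemma is due to Chudnovsky, Kim, Liu, Seymour, and Thomass\'e \cite{CKLST}; we include a short proof.

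\begin{lemma}\label{lem:universal}
For every $\Delta$ there is a poset tournament $U$ in which every set of at most $\Delta$ vertices has a common out-neighbor.
\end{lemma}
\begin{proof}
The reverse of a poset tournament is a poset tournament, so it suffices to obtain common in-neighbors. We build $\Delta+1$ consecutive layers. For each set $X$ of at most $\Delta$ elements of earlier layers, the current layer has $(\Delta+1)^{\Delta+1}$ elements $v$, for which we declare $x\prec v$ for all $x\in X$. Take the transitive closure. Each element has fewer than $(\Delta+1)^\Delta$ predecessors.

Given a set $Y$ of at most $\Delta$ elements, choose a layer disjoint from $Y$, and let $X$ be the part of $Y$ in earlier layers. Some element $v$ of this layer that corresponds to $X$ is not a predecessor of any element of $Y$. Then $v\to y$ for every $y\in Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
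We may assume that $n\ge2$. Let $U$ be given by Lemma~\ref{lem:universal}, with vertex set $[u]$. Going through $D$ in a topological order, we find a homomorphism $f:D\to U$.

Let $T$ be a tournament on $N=n^C$ vertices. We may assume that it has no transitive subtournament of size $n$. By Theorem~\ref{thm:EH}, every set of $m=n^{O_\Delta(1)}$ vertices contains $U$, so $T$ has at least $\binom Nu/\binom mu\ge(N/m)^u$ copies of $U$. Put $t=\Delta+1$. A \emph{frame} is an array of vertices $(x_{i,a})_{i\in[u],a\in[t]}$ such that $x_{i,a}\to x_{j,b}$ whenever $i\to j$ in $U$. By $u$ applications of H\"older's inequality, there are at least $m^{-ut^u}N^{ut}$ frames.

Given a frame, let $A_i$ be the set of vertices $v$ such that, for all $j$ and $b$, we have $v\to x_{j,b}$ if $i\to j$, and $x_{j,b}\to v$ if $j\to i$. Call the frame \emph{bad} if, for some $i$, there is a set $Y\subseteq\bigcup_{j\to i}A_j$ of size at most $\Delta$ with fewer than $n$ common out-neighbors in $A_i$. The set $A_i$ does not depend on $x_{i,1},\dots,x_{i,t}$, and these vertices are all among the common out-neighbors of $Y$ in $A_i$. Choosing $i$, $Y$, and the other entries first, we see that there are at most
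\[
u(N+1)^\Delta N^{(u-1)t}n^t\le u2^\Delta n^tN^{ut-1}
\]
bad frames. If $C$ is large in terms of $\Delta$, some frame is therefore not bad.

Fix such a frame, and embed $D$ in a topological order, placing each vertex $v$ in $A_{f(v)}$. The images of the in-neighbors of $v$ have at least $n$ common out-neighbors in this set, so an unused one is always available.
\end{proof}

\section{Concluding remarks}\label{sec:conc}
Our proof of Theorem~\ref{thm:tame} uses compactness, and gives no explicit bound on the exponent in Theorem~\ref{thm:main}. It would be interesting to know whether the optimal exponent is polynomial in $\Delta$, as the lower bound of \cite{FHW} is.

For the same reason, our results say nothing about digraphs whose degrees grow at a specified rate with their order. In particular, they do not address the conjecture of Morawski and Wigderson \cite{MW} that oriented hypercubes have linear oriented Ramsey numbers.

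\begin{thebibliography}{99}\small

\bibitem{APS} N.~Alon, J.~Pach, and J.~Solymosi, Ramsey-type theorems with forbidden subgraphs, \emph{Combinatorica} \textbf{21} (2001), 155--170.

\bibitem{BMSW2} D.~Brada\v c, P.~Morawski, B.~Sudakov, and Y.~Wigderson, Ordered Ramsey numbers of graphs with $m$ edges, 2024. arXiv:2412.17599.

\bibitem{BMSW} D.~Brada\v c, P.~Morawski, B.~Sudakov, and Y.~Wigderson, Ramsey numbers of digraphs with local edge structure, 2025. arXiv:2509.05055.

\bibitem{BLS} M.~Buci\'c, S.~Letzter, and B.~Sudakov, Directed Ramsey number for trees, \emph{J. Combin. Theory Ser. B} \textbf{137} (2019), 145--177.

\bibitem{CKLST} M.~Chudnovsky, R.~Kim, C.-H.~Liu, P.~Seymour, and S.~Thomass\'e, Domination in tournaments, \emph{J. Combin. Theory Ser. B} \textbf{130} (2018), 98--113.

\bibitem{CSSS} M.~Chudnovsky, A.~Scott, P.~Seymour, and S.~Spirkl, Erd\H os--Hajnal for graphs with no 5-hole, \emph{Proc. Lond. Math. Soc.} \textbf{126} (2023), 997--1014.

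\bibitem{CRST} V.~Chv\'atal, V.~R\"odl, E.~Szemer\'edi, and W.~T.~Trotter, Jr., The Ramsey number of a graph with bounded maximum degree, \emph{J. Combin. Theory Ser. B} \textbf{34} (1983), 239--243.

\bibitem{Dra} N.~Dragani\'c, F.~Dross, J.~Fox, A.~Gir\~ao, F.~Havet, D.~Kor\'andi, W.~Lochet, D.~Munh\'a Correia, A.~Scott, and B.~Sudakov, Powers of paths in tournaments, \emph{Combin. Probab. Comput.} \textbf{30} (2021), 894--898.

\bibitem{EH} P.~Erd\H os and A.~Hajnal, Ramsey-type theorems, \emph{Discrete Appl. Math.} \textbf{25} (1989), 37--52.

\bibitem{FHW} J.~Fox, X.~He, and Y.~Wigderson, Ramsey numbers of sparse digraphs, \emph{Israel J. Math.} \textbf{263} (2024), 1--48.

\bibitem{FS} J.~Fox and B.~Sudakov, Dependent random choice, \emph{Random Structures Algorithms} \textbf{38} (2011), 68--99.

\bibitem{FK} A.~Frieze and R.~Kannan, Quick approximation to matrices and applications, \emph{Combinatorica} \textbf{19} (1999), 175--220.

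\bibitem{Gol} R.~Goldblatt, \emph{Lectures on the Hyperreals}, Springer, 1998.

\bibitem{GR} R.~L.~Graham and B.~L.~Rothschild, Ramsey's theorem for $n$-parameter sets, \emph{Trans. Amer. Math. Soc.} \textbf{159} (1971), 257--292.

\bibitem{GRS} R.~L.~Graham, B.~L.~Rothschild, and J.~H.~Spencer, \emph{Ramsey Theory}, 2nd ed., Wiley, 1990.

\bibitem{Haj} S.~Hajebi, Lexicographic amplification for directed hypergraphs, 2026. arXiv:2612.06264.

\bibitem{Hau} D.~Haussler, Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension, \emph{J. Combin. Theory Ser. A} \textbf{69} (1995), 217--232.

\bibitem{HZZ} S.~Huang, Y.~Zhou, and Y.~Zhou, The Erd\H os--Hajnal property for paths, 2026. arXiv:2611.01963.

\bibitem{LV} M.~Li and P.~Vit\'anyi, \emph{An Introduction to Kolmogorov Complexity and Its Applications}, 3rd ed., Springer, 2008.

\bibitem{MW} P.~Morawski and Y.~Wigderson, Oriented Ramsey numbers of graded digraphs, 2024. arXiv:2405.01069.

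\bibitem{Nash} J.~Nash, Non-cooperative games, \emph{Ann. of Math. (2)} \textbf{54} (1951), 286--295.

\bibitem{NR} J.~Ne\v set\v ril and V.~R\"odl, Partitions of finite relational and set systems, \emph{J. Combin. Theory Ser. A} \textbf{22} (1977), 289--312.

\bibitem{Ngu} T.~H.~Nguyen, Erd\H os--Hajnal for excluding paths, 2026. arXiv:2610.24887.

\bibitem{NSS} T.~Nguyen, A.~Scott, and P.~Seymour, Induced subgraph density. VI. Bounded VC-dimension, 2023. arXiv:2312.15572.

\bibitem{Rod} V.~R\"odl, On universality of graphs with uniformly distributed edges, \emph{Discrete Math.} \textbf{59} (1986), 125--134.

\bibitem{RW} V.~R\"odl and P.~Winkler, A Ramsey-type theorem for orderings of a graph, \emph{SIAM J. Discrete Math.} \textbf{2} (1989), 402--406.

\end{thebibliography}
\end{document}
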